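\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\err}{\operatorname{err}}

\begin{document}

\title{Optimal tomography from random Pauli measurements\\ with polarization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The standard way to probe an $n$-qubit state is to measure every qubit in an independent, uniformly random Pauli basis.
The best available guarantee for learning a pure state to infidelity $\varepsilon$ from such data requires $\mathcal{O}(n3^n/\varepsilon)$ copies.
We show that $\mathcal{O}(2^n/\varepsilon)$ copies suffice for every pure state.
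This matches the lower bound for arbitrary joint measurements, with no logarithmic loss.
Our estimator runs in time polynomial in $2^n$ and the number of copies, and it tolerates impurity in the state.
Following the polarization method of phase retrieval, we assemble local relative phases into a connection Laplacian.
Its spectral gap can be exponentially small, but an entropy argument shows that it always has few small eigenvalues.
\end{abstract}

\section{Introduction}

Put $d:=2^n$, and let $\Omega\subseteq\CC^2$ consist of six unit vectors, namely an eigenbasis for each of the Pauli matrices $X,Y,Z$.
We identify $u\in\Omega^n$ with $u_1\otimes\cdots\otimes u_n\in\CC^d$.
Suppose each qubit of a state $\rho$ is measured in one of the three bases, chosen independently and uniformly.
The bases and outcomes together form a random $u\in\Omega^n$ with
\begin{equation}
\label{eq.model}
\Pr(u)=3^{-n}\,u^*\rho u.
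\end{equation}
We call this a \emph{random Pauli measurement}.
It uses no entangling gates and no feedback, and it is the data source for local classical shadows~\cite{HKP}.
\emph{Pure-state tomography} is the problem of estimating a unit vector $\psi$ from measurements of $N$ copies of $\rho=\psi\psi^*$.
The quality of a unit vector $\tilde\psi$ is measured by its \emph{infidelity} $1-|\tilde\psi^*\psi|^2$.
Since $u^*\rho u=|u^*\psi|^2$, this is phase retrieval under counting noise.

If arbitrary joint measurements are allowed, then $\Theta(2^n/\varepsilon)$ copies are necessary and sufficient for infidelity $\varepsilon$; see~\cite{Hayashi,SSW}.
This benchmark suggests two questions:
\begin{itemize}
\item[(i)] Is it attained by some nonadaptive design of single-qubit measurements?
\item[(ii)] Is it attained by the standard design \eqref{eq.model}?
\end{itemize}

Question (i) was posed by Grewal, Gupta, He, Sen and Singhal~\cite{GGHSS}, who answered it up to polylogarithmic factors and in nearly linear time.
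Their design is built around their algorithm: it measures long prefixes of the qubits in the $Z$ basis, which is exponentially unlikely under \eqref{eq.model}.
For question (ii) the gap has been exponential.
When all $3^n$ settings receive equal weight, Gu\c{t}\u{a}, Kahn, Kueng and Tropp~\cite{GKKT} proved that projected least squares succeeds with $\mathcal{O}(n3^n/\varepsilon)$ copies.
(A rate of nearly $2^n/\varepsilon$ was announced for thresholded least squares in~\cite{BGK}, but that paper was later corrected.)
As explained in~\cite{GGHSS}, the variance bound behind the factor $3^n$ is tight even for product states, so a different estimator is called for.

We answer (ii), and hence (i), affirmatively.
The starting point is the polarization method of Alexeev, Bandeira, Fickus and Mixon~\cite{ABFM}.
They interfere pairs of measurement vectors along the edges of an expander, read off relative phases by polarization, prune unreliable vertices, and synchronize the phases with a connection Laplacian.
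Polarization has been used before to design measurement bases for tomography~\cite{Goyeneche}.
Here there is nothing to design, because $\Omega^n$ already contains the required interference.
The price is that we cannot choose the graph, and once it is weighted by the unknown state, it need not expand.
Our main new ingredient replaces the spectral gap: the connection Laplacian always has at most $d^{0.35}$ eigenvalues below a fixed constant.
Polarization therefore confines $\psi$ to a small subspace, where we can afford to finish with linear estimators.

Section~2 constructs the Laplacian from exact intensities.
Section~3 gives the estimator for finitely many copies and states the main theorem.
Section~4 discusses what remains open, and the longer proofs are in the appendix.

\section{The noiseless case}

We first suppose that the intensities $|u^*\psi|^2$ are known exactly.
For $u\in\Omega^m$, define the \emph{snapshot} $R_u:=\bigotimes_{j=1}^m(3u_ju_j^*-I)$.
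For every $2^m\times 2^m$ matrix $A$,
\begin{equation}
\label{eq.frame}
\sum_{u\in\Omega^m}3^{-m}uu^*=I,
\qquad
\sum_{u\in\Omega^m}3^{-m}(u^*Au)R_u=A.
\end{equation}
Indeed, both identities tensorize, and for $m=1$ the second is checked on $A=I,X,Y,Z$.
Taking $m=n$ recovers $\psi\psi^*$, but with large noise amplification.
We will instead take $m=1$.
Up to phases, $\Omega$ consists of $e_0$, $e_1$ and $(e_0+\mathrm{i}^ke_1)/\sqrt2$ for $k=0,\ldots,3$, so this case is a polarization identity.
It is stable in the following sense.

\begin{lemma}[Stable polarization]
\label{lem.polarization}
Take $x\in\CC^2$ and a $2\times2$ matrix $A\succeq0$.
Let $\Pi=yy^*$, where $y$ is a top unit eigenvector of $A$, and put
$\kappa^2:=\frac13\sum_{u\in\Omega}(\sqrt{u^*Au}-|u^*x|)^2$.
Then $\|(I-\Pi)x\|\leq20\kappa$.
\end{lemma}

\begin{proof}
We may assume $\|x\|>20\kappa$.
Put $\Delta:=A-xx^*$.
Since $\|R_u\|=2$, \eqref{eq.frame} and the Cauchy--Schwarz inequality give
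\[
\|\Delta\|\leq\tfrac23\sum_{u\in\Omega}\big|u^*Au-|u^*x|^2\big|
\leq2\kappa(2\|x\|+\kappa)\leq4.1\kappa\|x\|\leq0.205\|x\|^2.
\]
Hence $|x^*y|^2\geq y^*Ay-\|\Delta\|\geq\|x\|^2-2\|\Delta\|\geq0.59\|x\|^2$.
Also $(I-\Pi)Ay=0$, so $(x^*y)(I-\Pi)x=-(I-\Pi)\Delta y$.
Therefore $\|(I-\Pi)x\|\leq\|\Delta\|/|x^*y|\leq6\kappa$.
\end{proof}

Now view $\Omega^n$ as the vertex set of a Hamming graph.
A qubit $j$ and a string $v\in\Omega^{n-1}$ determine a \emph{line}, consisting of the six vertices that agree with $v$ away from $j$.
Let
\[
B_{j,v}:=3^{-(n-1)/2}(v^*\otimes I_j)\colon\CC^d\to\CC^2,
\]
where $v^*$ acts on the qubits other than $j$.
By \eqref{eq.frame}, $\sum_vB_{j,v}^*B_{j,v}=I$ for each $j$.
Polarizing the six intensities on a line determines $B_{j,v}\psi$ up to phase, and so it determines a rank-one projection $\Pi_{j,v}$ that fixes this vector.
For any family $\Pi=\{\Pi_{j,v}\}$ of rank-one orthogonal projections on $\CC^2$, define the \emph{connection Laplacian}
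\begin{equation}
\label{eq.laplacian}
L(\Pi):=\frac1n\sum_{j=1}^n\sum_{v\in\Omega^{n-1}}B_{j,v}^*(I-\Pi_{j,v})B_{j,v}.
\end{equation}
The form $x^*L(\Pi)x$ measures how badly the coefficients $u^*x$ violate the ratios prescribed along the lines.
Operators of this kind were introduced for state certification by Huang, Preskill and Soleimanifar~\cite{HPS}; see also~\cite{CZ} for a version with random local bases.

With exact data, $\psi$ lies in the kernel of $L(\Pi)$.
With inexact data, Lemma~\ref{lem.polarization} keeps it near the kernel.
To say this precisely, for $\sigma,\sigma'\succeq0$ put $q_\sigma(u):=u^*\sigma u$ and define the \emph{Hellinger distance} by
\[
H(\sigma,\sigma')^2:=\sum_{u\in\Omega^n}3^{-n}\Big(\sqrt{q_\sigma(u)}-\sqrt{q_{\sigma'}(u)}\Big)^2.
\]
Suppose each $\Pi_{j,v}$ projects onto a top eigenvector of $B_{j,v}\sigma B_{j,v}^*$.
Summing Lemma~\ref{lem.polarization} over all lines gives
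\begin{equation}
\label{eq.energy}
\psi^*L(\Pi)\psi\leq400\,H(\sigma,\psi\psi^*)^2.
\end{equation}

A constant spectral gap would now determine $\psi$ stably, as in~\cite{ABFM}.
There is no such gap in general.
Take $\psi_\pm:=(e_0^{\otimes n}\pm e_1^{\otimes n})/\sqrt2$ and the exact Laplacian of $\psi_+$.
Whenever $v$ contains $e_0$ or $e_1$, we have $B_{j,v}\psi_-=\pm B_{j,v}\psi_+$, and so $\psi_-^*L(\Pi)\psi_-\leq(2/3)^{n-1}$.
However, there cannot be many such directions.
Let $h$ denote the binary entropy function, in bits.

\begin{theorem}[Few small eigenvalues]
\label{thm.few}
For every family $\Pi$ and every $\tau\in(0,\frac12]$, the matrix $L(\Pi)$ has at most $2^{(1/3+h(\tau))n}$ eigenvalues in $[0,\tau]$, counted with multiplicity.
\end{theorem}

We will use $\tau=10^{-3}$, for which $\frac13+h(\tau)<0.35$.
The theorem makes no assumption on $\Pi$, so it applies equally well to projections computed from noisy data.

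\section{The noisy case}

We now have only $N$ independent samples from \eqref{eq.model}.
We also allow the state to be impure: throughout, $\psi$ is a unit vector and $\rho$ is a density matrix with
\begin{equation}
\label{eq.impure}
\rho\succeq(1-\eta)\psi\psi^*,\qquad 0\leq\eta\leq\tfrac12.
\end{equation}
Our procedure maintains a subspace $W\subseteq\CC^d$.
Writing $P$ for the orthogonal projection onto $W$ and $Q:=I-P$, we track $\dim W$ and
\[
\err(W):=\|Q\psi\|^2.
\]

In view of \eqref{eq.energy}, the first task is to find a matrix $\sigma$ that is close to $\psi\psi^*$ in Hellinger distance.
Maximizing the likelihood over density matrices is a convex problem, but it has $d^2-1$ parameters.
To control this freedom, we penalize the weight that $\sigma$ places outside the current subspace.
The fitted matrix then yields a better subspace.
The penalty parameter $\theta\in(0,1]$ is a universal constant, fixed in Corollary~\ref{cor.contraction}.

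\medskip
\noindent\textbf{Algorithm 1 (fitting and polarizing)}\\
\emph{Input:} a subspace $W$ and fresh outcomes $u^{(1)},\ldots,u^{(N)}$.
\begin{enumerate}
\item Find a density matrix $\hat\sigma$ that maximizes $\sum_i\log q_\sigma(u^{(i)})-2\theta N\tr(Q\sigma)$ to within an additive error of $1$.
\item Let $\Pi_{j,v}$ project onto a top eigenvector of $B_{j,v}\hat\sigma B_{j,v}^*$.
\item Output the span $W'$ of the eigenvectors of $L(\Pi)$ with eigenvalue at most $10^{-3}$.
\end{enumerate}

Iterating on batches of doubling size produces a subspace of dimension at most $d^{0.35}$ whose error is already of the optimal order.
It remains to locate $\psi$ inside this subspace.
A single matrix entry of an $m$-qubit snapshot has variance at most $\lambda^m$, where
\[
\lambda:=7/4<2^{0.81}
\]
(Lemma~\ref{lem.variance}).
This is too large for us to estimate all $d^{0.7}$ entries at once with $m=n$.
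Instead, we shrink the subspace by polarizing over blocks of qubits in place of single qubits.

Fix $r<n$ and put $m:=n-r$.
A prefix $v\in\Omega^r$ defines the map $B_v:=3^{-r/2}(v^*\otimes I)\colon\CC^d\to\CC^{2^m}$, and $\sum_vB_v^*B_v=I$.
Averaging the snapshots of the last $m$ qubits over the samples with prefix $v$ estimates the conditional state of those qubits.
Conditioning on prefixes is also central in~\cite{GGHSS}, although here the prefix is measured in random bases.
As in~\cite{ABFM}, we discard the estimates that are unreliable.

\medskip
\noindent\textbf{Algorithm 2 (pruning and synchronizing)}\\
\emph{Input:} a subspace $W$, parameters $r<n$ and $K\geq1$, and $N$ fresh outcomes.
\begin{enumerate}
\item For $v\in\Omega^r$, let $N_v$ count the outcomes with prefix $v$, and put $c_v:=\tr(B_vPB_v^*)$.
\item Keep $v$ if $N_v>K\lambda^mc_v$, and prune it otherwise.
\item For each kept $v$, let $\bar R_v$ be the average snapshot of the last $m$ qubits over these $N_v$ outcomes. Put $\hat A:=\sum_{v\text{ kept}}B_v^*\bar R_vB_v$.
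\item Output the span $W'$ of the eigenvectors of $P\hat AP$ with eigenvalue at least $\frac12$.
\end{enumerate}

Here $I-\hat A$ is an empirical block version of \eqref{eq.laplacian}.
Six rounds make the subspace small enough for a direct estimate.

\medskip
\noindent\textbf{Measurement Design}
\begin{itemize}
\item Perform an independent random Pauli measurement on each of $N$ copies of $\rho$.
\end{itemize}
\noindent\textbf{Tomography Procedure}
\begin{itemize}
\item Let $k$ be the largest integer with $9\cdot2^kd\leq N$, and put $N_0:=2^kd$. (If $k<1$, output any unit vector.) Each step below uses its own batch of outcomes.
\item Start from $W=\{0\}$. For $i=1,\ldots,k$, update $W$ by Algorithm~1 with $2^id$ outcomes.
\item For $\ell=1,\ldots,6$, put $a_\ell:=0.35-0.05\ell$ and update $W$ by Algorithm~2 with $r=\lfloor a_\ell n\rfloor$, $K=d^{0.05}$ and $N_0$ outcomes.
\item Let $\bar R$ be the average of the $n$-qubit snapshots of $N_0$ outcomes. Output a top unit eigenvector $\tilde\psi$ of $P\bar RP$.
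\end{itemize}

\begin{theorem}
\label{thm.main}
There is a universal constant $C$ such that the following holds for all $n$ and $N$, and all $\rho,\psi,\eta$ satisfying \eqref{eq.impure}.
With probability at least $0.9$, the Tomography Procedure outputs a unit vector $\tilde\psi$ with
\[
1-|\tilde\psi^*\psi|^2\leq C\Big(\frac{2^n}{N}+\eta\Big).
\]
For any $\delta\in(0,1)$, splitting the same data into groups gives an estimate with infidelity at most $C(2^n\log(2/\delta)/N+\eta)$ with probability at least $1-\delta$.
Both estimates are computed with $\operatorname{poly}(2^n,N)$ arithmetic operations and Hermitian eigendecompositions.
\end{theorem}

For $\eta=0$, the theorem gives infidelity $\varepsilon$ from $\mathcal{O}(2^n/\varepsilon)$ copies.
By the lower bound quoted in the introduction, no measurement of any kind improves on this by more than a constant factor.
The saving over~\cite{GKKT} is a factor of order $n(3/2)^n$.
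Compared with~\cite{GGHSS}, we remove the logarithmic factors and the need for a special design, while their algorithm remains faster.
The procedure does not need to know $\eta$.

The theorem also applies to an unknown $n$-qubit unitary $U$.
Prepare $\bar v$ for a uniformly random $v\in\Omega^n$, apply $U$, and perform a random Pauli measurement with outcome $u$.
The pair $(v,u)$ has probability $18^{-n}|u^*U\bar v|^2$, which is the law \eqref{eq.model} for the $2n$-qubit Choi state $d^{-1/2}\sum_ie_i\otimes Ue_i$.
Thus $\mathcal{O}(4^n/\varepsilon)$ such experiments learn this state to infidelity $\varepsilon$, without ancillas or entangled inputs.

\section{Concluding remarks}

The polarization method survives the loss of expansion, provided that the Laplacian has few small eigenvalues.
For random Pauli measurements this holds for every state, and it makes the standard experiment optimal up to a constant.

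Many experiments measure each of the $3^n$ settings a fixed number $T$ of times.
Such a record can simulate $\lfloor T3^n/2\rfloor$ independent random Pauli measurements, except with probability at most $3^n\ee^{-T/6}$ (by the Chernoff bound).
Theorem~\ref{thm.main} therefore covers this design once $T$ exceeds a constant multiple of $n$.

Several questions remain.
We have not optimized the constants, which are large, and we make no claim about practical performance.
We do not know whether nearly linear time is possible for \eqref{eq.model}, or whether ordinary maximum likelihood attains the same rate.
Finally, our treatment of mixed states is limited to the perturbative form \eqref{eq.impure}.

\section{Appendix}

Below, $C$ denotes a universal constant whose value may change from line to line.

\subsection{Small eigenvalues}

We prove Theorem~\ref{thm.few}.
Bounding the number of small eigenvalues in place of a gap is familiar from work on unique games~\cite{ABS}.
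The computation below is in the spirit of uncertainty relations with quantum side information; see~\cite{CBTW}.
We use the chain rule for von Neumann entropy $S$ (in bits), and strong subadditivity in the form $S(A|BC)\leq S(A|B)$.

\begin{proof}[Proof of Theorem~\ref{thm.few}]
Suppose $D\geq1$ eigenvalues lie in $[0,\tau]$, and let $\sigma$ be the projection onto their eigenspaces divided by $D$.
Then $S(\sigma)=\log_2D$ and $\tr(\sigma L(\Pi))\leq\tau$.
Purify $\sigma$ with a reference system $E$.

Fix a setting $b\in\{X,Y,Z\}^n$, measure the $n$ qubits in these bases, and let $\xi\in\{0,1\}^n$ be the outcome.
Conditioned on $\xi$, the state of $E$ is pure, so $S(E|\xi)=0$.
Writing $\xi_{-j}$ for $\xi$ without its $j$th bit, we obtain
\[
\log_2D=S(E)=S(\xi)-S(\xi|E)\leq n-\sum_{j=1}^nS(\xi_j|\xi_{-j}E).
\]
Moreover,
\[
S(\xi_j|\xi_{-j}E)=S(\xi_j|\xi_{-j})+S(E|\xi)-S(E|\xi_{-j})=S(\xi_j|\xi_{-j})-S(E|\xi_{-j}).
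\]

Now average over a uniformly random $b$.
The qubits other than $j$ produce $v\in\Omega^{n-1}$ with probability $w_{j,v}:=\tr(B_{j,v}\sigma B_{j,v}^*)$.
Given $v$, and before it is measured, qubit $j$ has state $\sigma_{j,v}:=B_{j,v}\sigma B_{j,v}^*/w_{j,v}$, and its joint state with $E$ is pure.
Hence the average of $S(E|\xi_{-j})$ is $\sum_vw_{j,v}S(\sigma_{j,v})$.

The basis $b_j$ is independent of $v$.
If $\beta\in\mathbb{R}^3$ is the Bloch vector of $\sigma_{j,v}$, then the inequality $h(\frac{1+x}2)\geq1-x^2$ shows that the average entropy of $\xi_j$ given $v$ and $b_j$ is
\[
\frac13\sum_{a=1}^3h\Big(\frac{1+\beta_a}{2}\Big)\geq1-\frac{\|\beta\|^2}{3}\geq\frac23.
\]
Combining these facts gives
\[
\log_2D\leq\frac n3+\sum_{j,v}w_{j,v}S(\sigma_{j,v}).
\]
Finally, a projective measurement cannot decrease entropy, so $S(\sigma_{j,v})\leq h(\tr((I-\Pi_{j,v})\sigma_{j,v}))$.
The weights $w_{j,v}/n$ sum to $1$.
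By the concavity of $h$, the last sum is at most $n\,h(\tr(\sigma L(\Pi)))\leq n\,h(\tau)$.
\end{proof}

\subsection{Penalized likelihood}

The first step of Algorithm~1 has the following guarantee.

\begin{theorem}
\label{thm.likelihood}
There is a universal constant $C_1\geq1$ such that, for every $\theta\in(0,1]$ and every fixed subspace $W$ with $\dim W\leq d^{0.35}$,
\[
\EE\,H(\hat\sigma,\psi\psi^*)^2\leq C_1\Big(\theta\err(W)+\eta+\frac{d}{\theta N}\Big).
\]
\end{theorem}

The proof borrows three standard devices: the comparison with a midpoint used for likelihoods over convex classes~\cite{vdG}, the PAC-Bayesian change of measure~\cite{Catoni}, and determinant maximization~\cite{KW}.
The point that avoids a logarithmic loss is to write the test function of a mixed state as a Gaussian average of test functions indexed by vectors.

We first set notation.
Put $p(u):=|u^*\psi|^2$ and $\mu(u):=3^{-n}p(u)$.
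By \eqref{eq.impure}, the law of each $u^{(i)}$ dominates $(1-\eta)\mu$.
We may therefore couple the data, independently over $i$, to a sample from $\mu$ so that each pair disagrees with probability at most $\eta$.
Let $\mu_N$ be the empirical measure of this ideal sample, and let $\nu$ be the number of disagreements.
We write $\mu g$ and $\mu_Ng$ for integrals of $g$.
Since $\ee^x\leq1+x+x^2$ for $|x|\leq1$,
\begin{equation}
\label{eq.mgf}
\EE\exp\big(\alpha N(\mu_N-\mu)g\big)\leq\exp\big(\alpha^2N\mu g^2\big)
\qquad\text{whenever }|g|\leq1,\ |\alpha|\leq\tfrac12.
\end{equation}

For $\sigma\succeq0$, define
\[
f_\sigma:=\frac{q_\sigma-p}{q_\sigma+p}\in[-1,1]
\]
wherever the denominator is positive.
For density matrices $\sigma$, put
\[
J(\sigma):=-\mu f_\sigma+\theta\tr(Q\sigma),
\qquad
G(\sigma):=\mu_Nf_\sigma-\theta\tr(Q\sigma).
\]
On the support of $\mu$, the function $f_\sigma$ is continuous and concave in $\sigma$.
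Thus $J$ is continuous and convex, and $G$ is concave.
Since $\sum_u(q_\sigma-p)=0$,
\begin{equation}
\label{eq.curvature}
-\mu f_\sigma=\frac12\sum_u3^{-n}\frac{(q_\sigma-p)^2}{q_\sigma+p}\geq\frac12H(\sigma,\psi\psi^*)^2.
\end{equation}

Fix $t\geq1$ and set
\[
s:=C_0\Big(\theta\err(W)+\eta+\frac{dt}{\theta N}\Big),
\]
where $C_0\geq16$ is a large universal constant.
The set $\mathcal{B}$ of density matrices with $J(\sigma)\leq s$ is compact and convex.
Since $J(\psi\psi^*)=\theta\err(W)\leq s/16$, it contains a positive definite matrix.
Let $\sigma_0$ maximize the determinant on $\mathcal{B}$.
Differentiating $\log\det$ at $\sigma_0$ gives
\begin{equation}
\label{eq.john}
\tr(\sigma_0^{-1}\sigma)\leq d\qquad\text{for all }\sigma\in\mathcal{B}.
\end{equation}
Put $\mathcal{B}':=\{\sigma\in\mathcal{B}:\sigma\succeq\sigma_0/32\}$.
These sets do not depend on the sample.
Note that $\tr(Q\sigma)\leq s/\theta$ on $\mathcal{B}$, by \eqref{eq.curvature}.

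The next two lemmas control the fluctuations outside and inside $W$.
Both hold once $C_0$ is large enough.

\begin{lemma}
\label{lem.outside}
With probability at least $1-2\ee^{-t}$, every $\sigma\in\mathcal{B}'$ satisfies
$|(\mu_N-\mu)(f_\sigma-f_{P\sigma P})|\leq s/8$.
\end{lemma}

\begin{proof}
For $z\in\CC^d$ and $u$ in the support of $\mu$, put
\[
g_z(u):=\exp\big(-|u^*Pz|^2/p(u)\big)-\exp\big(-|u^*z|^2/p(u)\big).
\]
Then $|g_z|\leq1$.
Since $\zeta\mapsto\ee^{-|\zeta|^2}$ is $1$-Lipschitz on $\CC$, we also have $|g_z(u)|\leq|u^*Qz|/\sqrt{p(u)}$.
Hence $\mu g_z^2\leq\|Qz\|^2$ by \eqref{eq.frame}.

Let $\gamma_\sigma$ denote the complex Gaussian law $\CC\mathcal{N}(0,\sigma)$.
If $\zeta\sim\CC\mathcal{N}(0,a)$, then $\EE\,\ee^{-|\zeta|^2}=1/(1+a)$.
As $f_\sigma=1-2/(1+q_\sigma/p)$, it follows that
\[
f_\sigma-f_{P\sigma P}=2\int g_z\,d\gamma_\sigma(z).
\]

Take $\alpha:=\theta/32$ and $F_\pm(z):=\pm\alpha N(\mu_N-\mu)g_z-\alpha^2N\|Qz\|^2$.
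By \eqref{eq.mgf}, Fubini's theorem and Markov's inequality, with probability at least $1-2\ee^{-t}$ we have $\int\ee^{F_\pm}d\gamma_{\sigma_0}\leq\ee^t$ for both signs.
On this event, Jensen's inequality gives, for all $\sigma\in\mathcal{B}'$ simultaneously,
\[
\int F_\pm\,d\gamma_\sigma\leq\mathrm{KL}(\gamma_\sigma\|\gamma_{\sigma_0})+t.
\]
By \eqref{eq.john} and $\sigma\succeq\sigma_0/32$,
\[
\mathrm{KL}(\gamma_\sigma\|\gamma_{\sigma_0})=\tr(\sigma_0^{-1}\sigma)-d-\log\det(\sigma_0^{-1}\sigma)\leq d\log32.
\]
Since $\int\|Qz\|^2d\gamma_\sigma=\tr(Q\sigma)\leq s/\theta$, we conclude that
\[
|(\mu_N-\mu)(f_\sigma-f_{P\sigma P})|
\leq\frac{2\alpha s}{\theta}+\frac{2(d\log32+t)}{\alpha N}
\leq\frac s{16}+\frac{Cdt}{\theta N}\leq\frac s8.\qedhere
\]
\end{proof}

\begin{lemma}
\label{lem.inside}
With probability at least $1-2\ee^{-t}$, every $\sigma\in\mathcal{B}$ satisfies
$|(\mu_N-\mu)f_{P\sigma P}|\leq s/8$.
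\end{lemma}

\begin{proof}
Put $\mathcal{A}:=\{P\sigma P:\sigma\in\mathcal{B}\}$ and $w:=3\sqrt{s/\theta}$.
The triangle inequality for $\|\sigma^{1/2}u\|$ gives $|\sqrt{q_\sigma}-\sqrt{q_{P\sigma P}}|\leq\sqrt{q_{Q\sigma Q}}$, and so $H(\sigma,P\sigma P)^2\leq\tr(Q\sigma)$.
With \eqref{eq.curvature}, this shows that
\[
H(a,\psi\psi^*)\leq\sqrt{2s}+\sqrt{s/\theta}\leq w\qquad\text{for all }a\in\mathcal{A}.
\]
The function $x\mapsto(x^2-1)/(x^2+1)$ is $2$-Lipschitz, so for all $a,a'\succeq0$,
\begin{equation}
\label{eq.lipschitz}
\|f_a-f_{a'}\|_{L^2(\mu)}\leq2H(a,a').
\end{equation}
In particular, $\mu f_a^2\leq4w^2=36s/\theta$ on $\mathcal{A}$.

Next, we discretize $\mathcal{A}$.
For each $u$, the number $\sqrt{q_a(u)}$ lies within $3^{n/2}w$ of $\sqrt{p(u)}$.
Cut this range into $M:=\lceil6^n\ee^t\rceil$ equal intervals, each containing its left endpoint, and group the members of $\mathcal{A}$ according to the intervals that they occupy for all $u$.
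Since $q_a(u)$ is linear in $a$, the groups are determined by at most $6^nM$ half-spaces in a real space of dimension $D^2$, where $D:=\dim W$.
The usual count for hyperplane arrangements bounds the number of groups by $(6^nM+1)^{D^2}$.
As $D^2\leq d^{0.7}$, the logarithm of this number is at most $CD^2(n+t)\leq Cdt$.

Choose one representative $a'$ from each group.
By \eqref{eq.mgf} with $\alpha=\pm\theta/1152$ and a union bound, with probability at least $1-\ee^{-t}$ all representatives satisfy
\[
|(\mu_N-\mu)f_{a'}|\leq\frac s{32}+\frac{Cdt}{\theta N}\leq\frac s{16}.
\]
If $a$ is in the group of $a'$, then $H(a,a')\leq2\cdot6^{n/2}w/M$.
The statistic
\[
\chi^2:=\sum_{u:\mu(u)>0}\frac{(\mu_N(u)-\mu(u))^2}{\mu(u)}
\]
has mean at most $6^n/N$, so $\chi^2\leq\ee^t6^n/N$ with probability at least $1-\ee^{-t}$.
On this event, the Cauchy--Schwarz inequality and \eqref{eq.lipschitz} give
\[
|(\mu_N-\mu)(f_a-f_{a'})|\leq\frac{4\cdot6^{n/2}w}{M}\,\chi\leq\frac{4w}{\sqrt N}=12\sqrt{\frac{s}{\theta N}}\leq\frac s{16}.\qedhere
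\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.likelihood}]
Since $\EE\,\ee^\nu\leq\ee^{2\eta N}$, we have $\nu\leq2\eta N+t$ with probability at least $1-\ee^{-t}$.
Assume this and the conclusions of both lemmas, which together fail with probability at most $5\ee^{-t}$.
Then
\begin{equation}
\label{eq.uniform}
|G(\sigma)+J(\sigma)|=|(\mu_N-\mu)f_\sigma|\leq s/4\qquad\text{for all }\sigma\in\mathcal{B}'.
\end{equation}

Compare the objective of Algorithm~1 at $\hat\sigma$ and at $(\hat\sigma+\psi\psi^*)/2$.
Using $\log x\leq x-1$,
\[
\sum_if_{\hat\sigma}(u^{(i)})
\geq\sum_i\log\frac{2q_{\hat\sigma}(u^{(i)})}{q_{\hat\sigma}(u^{(i)})+p(u^{(i)})}
\geq\theta N\big(\tr(Q\hat\sigma)-\err(W)\big)-1.
\]
Passing to the ideal sample changes the left side by at most $2\nu$.
Hence
\[
G(\hat\sigma)\geq-\theta\err(W)-(1+2\nu)/N\geq-s/2.
\]

Put $\sigma_1:=(15\psi\psi^*+\sigma_0)/16$ and $\bar\sigma:=(\hat\sigma+\sigma_1)/2$.
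Convexity gives $J(\sigma_1)\leq s/8$, so $\sigma_1\in\mathcal{B}'$, and $G(\sigma_1)\geq-3s/8$ by \eqref{eq.uniform}.
Every $\sigma$ on the segment from $\sigma_1$ to $\bar\sigma$ satisfies $\sigma\succeq\sigma_0/32$, and also $G(\sigma)\geq-s/2$ by concavity.
If $J(\bar\sigma)>s$, then some such $\sigma$ has $J(\sigma)=s$.
This point lies in $\mathcal{B}'$, so \eqref{eq.uniform} gives $G(\sigma)\leq-3s/4$, a contradiction.
Therefore $J(\bar\sigma)\leq s$.

By \eqref{eq.curvature}, $H(\bar\sigma,\psi\psi^*)\leq\sqrt{2s}$ and $H(\sigma_1,\psi\psi^*)\leq\sqrt s/2$.
The scalar inequality $|\sqrt x-\sqrt y|\leq4|\sqrt{(x+y)/2}-\sqrt y|$ gives $H(\hat\sigma,\sigma_1)\leq4H(\bar\sigma,\sigma_1)$.
Consequently,
\[
H(\hat\sigma,\psi\psi^*)\leq4\big(\sqrt2+\tfrac12\big)\sqrt s+\tfrac12\sqrt s\leq\sqrt{70s}.
\]
This holds with probability at least $1-5\ee^{-t}$ for each $t\geq1$, and integrating over $t$ proves the theorem.
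\end{proof}

\begin{corollary}
\label{cor.contraction}
Fix $\theta:=1/(1.6\cdot10^6C_1)$.
If $\dim W\leq d^{0.35}$, then the output of Algorithm~1 satisfies $\dim W'\leq d^{0.35}$ and
\[
\EE\err(W')\leq\tfrac14\err(W)+C(\eta+d/N).
\]
\end{corollary}

\begin{proof}
The dimension bound is Theorem~\ref{thm.few}.
Since $L(\Pi)\succeq0$, \eqref{eq.energy} gives
$\err(W')\leq10^3\,\psi^*L(\Pi)\psi\leq4\cdot10^5H(\hat\sigma,\psi\psi^*)^2$.
Now apply Theorem~\ref{thm.likelihood}.
\end{proof}

\subsection{Variance of snapshots}

We need a variance bound with base strictly less than $2$.
The first such bound is due to Acharya, Dharmavarapu, Liu and Yu~\cite{ADLY}, and a sharp version, with a smaller base than ours, is reported in~\cite[\S10.30.25]{Senge}.
We include a short proof of the form that we use.

\begin{lemma}
\label{lem.variance}
Let $u$ be the outcome of a random Pauli measurement of an $m$-qubit density matrix $\pi$.
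Then $\EE R_u=\pi$, and $\EE|x^*R_uy|^2\leq\lambda^m\|x\|^2\|y\|^2$ for all $x,y\in\CC^{2^m}$.
\end{lemma}

\begin{proof}
The first claim is \eqref{eq.frame}.
For the second, take unit vectors $x,y$.
On $(\CC^2)^{\otimes3}$, let $F_{ab}$ swap factors $a$ and $b$.
Grouping tensor factors by qubit,
\[
\EE|x^*R_uy|^2=\tr\big((\pi\otimes xx^*\otimes yy^*)(VF_{23})^{\otimes m}\big),
\qquad
V:=\frac13\sum_{\omega\in\Omega}\omega\omega^*\otimes R_\omega\otimes R_\omega.
\]
For the eigenvectors of a Pauli matrix $\mathsf{p}$, we have $\omega\omega^*=(I\pm\mathsf{p})/2$ and $R_\omega=(I\pm3\mathsf{p})/2$.
Also $\sum_{\mathsf{p}}\mathsf{p}\otimes\mathsf{p}$ is twice the swap minus the identity.
Hence
\[
V=\frac14\Big(I+\sum_{\mathsf{p}}(\mathsf{p}\otimes\mathsf{p}\otimes I+\mathsf{p}\otimes I\otimes\mathsf{p}+3I\otimes\mathsf{p}\otimes\mathsf{p})\Big)
=\frac12(F_{12}+F_{13}+3F_{23}-2I).
\]
Three qubits have no totally antisymmetric subspace, so $F_{12}+F_{13}+F_{23}=3\Sigma$, where $\Sigma$ projects onto the symmetric subspace.
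Let $\Lambda:=(I-F_{23})/2$ be the singlet projection on the last two factors.
Then $V=\frac32\Sigma-2\Lambda$ and $\Sigma\Lambda=0$, so
\[
0\preceq VF_{23}=\tfrac32\Sigma+2\Lambda\preceq\tfrac32I+\tfrac12\Lambda.
\]
For $T\subseteq\{1,\ldots,m\}$, the product $\Lambda_T$ of the singlet projections at the qubits in $T$ projects onto a maximally entangled state of those qubits.
Therefore
$\tr((xx^*\otimes yy^*)\Lambda_T)\leq\tr((I\otimes yy^*)\Lambda_T)=2^{-|T|}$.
Expanding $(\frac32I+\frac12\Lambda)^{\otimes m}$ now gives the bound $(\frac32+\frac14)^m$.
\end{proof}

\subsection{Pruning and synchronizing}

Algorithm~2 reduces the dimension at a controlled cost in error.

\begin{theorem}
\label{thm.shrink}
For every fixed subspace $W$ of dimension $D$, the output of Algorithm~2 satisfies
\[
\EE\dim W'\leq4\cdot2^r+\frac{4D}{K},
\qquad
\EE\err(W')\leq C\Big(\err(W)+\eta+\frac{6^r+K\lambda^mD}{N}\Big).
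\]
\end{theorem}

\begin{proof}
Put $p_v:=\tr(B_v\rho B_v^*)$ and $\psi_v:=B_v\psi$, and let $\pi_v:=B_v\rho B_v^*/p_v$ when $p_v>0$.
By \eqref{eq.impure}, $\|\psi_v\|^2\leq2p_v$.
The count $N_v$ is binomial with parameters $N$ and $p_v$, so
\begin{equation}
\label{eq.binomial}
\EE\frac{p_v}{N_v+1}\leq\frac1N.
\end{equation}
Note also that $\sum_vc_v=D$.

Condition for now on the prefixes of all $N$ outcomes.
This determines which $v$ are kept.
The suffixes are then independent, and a suffix that follows $v$ is a random Pauli measurement of $\pi_v$.
Thus $\hat A$ has conditional mean
\[
A:=\sum_{v\text{ kept}}B_v^*\pi_vB_v,
\qquad\text{where}\qquad
0\preceq A\preceq I,\quad\tr A\leq6^r3^{-r}=2^r.
\]
Put $\Delta:=P(\hat A-A)P$, and write $\EE'$ for conditional expectation.
For $y\in W$, apply Lemma~\ref{lem.variance} to $B_vx$ and $B_vy$, and sum over $x$ in an orthonormal basis of $W$.
The result is
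\begin{equation}
\label{eq.noise}
\EE'\|\Delta y\|^2\leq\sum_{v\text{ kept}}\frac{\lambda^mc_v}{N_v}\|B_vy\|^2\leq\frac{\|y\|^2}{K}.
\end{equation}
In particular, $\EE\|\Delta\|_F^2\leq D/K$.

Let $P'$ project onto $W'\subseteq W$, and put $D':=\dim W'$.
Then
\[
\frac{D'}2\leq\tr(P'\hat A)\leq\tr A+\sqrt{D'}\,\|\Delta\|_F\leq2^r+\frac{D'}4+\|\Delta\|_F^2,
\]
which proves the first claim.

For the second claim, take $y:=P\psi$, so that $\|\psi-y\|^2=\err(W)$.
The eigenvalues of $P\hat AP$ outside $W'$ are less than $\frac12$, so
\[
\|y-P'y\|\leq2\|y-P\hat APy\|=2\|P(I-A)y-\Delta y\|
\leq2\big(\|(I-A)\psi\|+\|\psi-y\|+\|\Delta y\|\big).
\]
Since $(I-A)^2\preceq I-A$, it follows that
\begin{equation}
\label{eq.three}
\err(W')\leq\|\psi-P'y\|^2\leq C\big(\err(W)+\psi^*(I-A)\psi+\|\Delta y\|^2\big).
\end{equation}

To bound the middle term, write
\[
\psi^*(I-A)\psi=\sum_{v\text{ pruned}}\|\psi_v\|^2+\sum_{v\text{ kept}}\big(\|\psi_v\|^2-\psi_v^*\pi_v\psi_v\big).
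\]
A pruned $v$ satisfies $1\leq(1+K\lambda^mc_v)/(N_v+1)$.
By \eqref{eq.binomial}, the first sum has mean at most $2(6^r+K\lambda^mD)/N$.
For a kept $v$, \eqref{eq.impure} gives $\psi_v^*\pi_v\psi_v\geq(1-\eta)\|\psi_v\|^4/p_v$, and so
\[
\|\psi_v\|^2-\psi_v^*\pi_v\psi_v\leq2\big(p_v-(1-\eta)\|\psi_v\|^2\big).
\]
The right side is nonnegative for every $v$, and its sum over all $v$ is $2\eta$.

For the last term of \eqref{eq.three}, substitute $\|B_vy\|^2\leq2\|B_v(\psi-y)\|^2+4p_v$ into the sum in \eqref{eq.noise}.
Every kept $v$ has $1/N_v\leq2/(N_v+1)$, so \eqref{eq.binomial} gives
\[
\EE\|\Delta y\|^2\leq\frac{2\err(W)}{K}+\frac{8\lambda^mD}{N}.
\]
These three estimates and \eqref{eq.three} prove the second claim.
\end{proof}

\subsection{Main result}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
We may assume $N\geq18d$, since otherwise the bound is trivial for $C\geq18$.
The procedure uses at most $9N_0\leq N$ outcomes, and $N_0>N/18$.
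Each batch is independent of the subspace that it updates, so the preceding results apply conditionally on earlier batches.
Put $\epsilon:=\eta+d/N_0$.

Let $x_i$ be the expected error after $i$ calls to Algorithm~1.
Then $x_0=1$, and Corollary~\ref{cor.contraction} gives $x_i\leq x_{i-1}/4+C(\eta+2^{-i})$.
By induction, $x_i\leq C'(\eta+2^{-i})$ with $C':=\max\{1,2C\}$.
The subspace $W_0$ at the end of this stage therefore satisfies
\[
\dim W_0\leq d^{0.35},\qquad\EE\err(W_0)\leq C\epsilon.
\]

Let $W_\ell$ be the subspace after $\ell$ calls to Algorithm~2, and put $a_0:=0.35$.
We claim that for $\ell=0,\ldots,6$,
\begin{equation}
\label{eq.induction}
\EE\dim W_\ell\leq Cd^{a_\ell},\qquad\EE\err(W_\ell)\leq C\epsilon.
\end{equation}
In round $\ell$ we have $2^r\leq d^{a_\ell}$ and $d^{a_{\ell-1}}/K=d^{a_\ell}$, so Theorem~\ref{thm.shrink} propagates the dimension bound.
Since $a_\ell\leq0.3$, we also have $6^r\leq d$ and
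\[
K\lambda^md^{a_{\ell-1}}
\leq2d^{\,0.05+0.81(1-a_\ell)+a_\ell+0.05}
=2d^{\,0.91+0.19a_\ell}\leq2d.
\]
Hence Theorem~\ref{thm.shrink} propagates the error bound as well.
There are only six rounds, so the constant in \eqref{eq.induction} is universal.

By Markov's inequality, with probability at least $0.95$ the final subspace $W=W_6$ has $\dim W\leq Cd^{0.05}$ and $\err(W)\leq C\epsilon$.
Condition on such a $W$.
Summing Lemma~\ref{lem.variance} over pairs of vectors from an orthonormal basis of $W$ gives
\[
\EE\|P(\bar R-\rho)P\|_F^2\leq\frac{\lambda^n(\dim W)^2}{N_0}\leq\frac{Cd^{0.91}}{N_0}\leq C\epsilon.
\]
Thus, with probability at least $0.9$ overall,
\[
\|P\bar RP-\psi\psi^*\|_F\leq\|P(\bar R-\rho)P\|_F+2\eta+2\sqrt{\err(W)}\leq C\sqrt\epsilon.
\]
A top unit eigenvector $\tilde\psi$ minimizes $\|P\bar RP-xx^*\|_F$ over unit vectors $x$.
Therefore
\[
1-|\tilde\psi^*\psi|^2=\tfrac12\|\tilde\psi\tilde\psi^*-\psi\psi^*\|_F^2\leq2\|P\bar RP-\psi\psi^*\|_F^2\leq C\epsilon,
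\]
which is the first assertion.

For the second, we may assume $N\geq18dg$ with $g:=\lceil4\log(2/\delta)\rceil$.
Run the procedure on $g$ disjoint groups of $\lfloor N/g\rfloor$ outcomes, and compare the estimates by the Frobenius distance between their projections.
By Hoeffding's inequality, with probability at least $1-\delta$, more than half of them lie within $\varrho:=C\sqrt{\eta+dg/N}$ of $\psi\psi^*$.
Select an estimate that is the center of a smallest ball containing more than half of the estimates.
This ball has radius at most $2\varrho$ and contains one of the accurate estimates, so its center is within $3\varrho$ of $\psi\psi^*$.

It remains to bound the running time.
The objective in Algorithm~1 is concave.
Replacing $\sigma$ by $(1-\frac1{8N})\sigma+\frac1{8Nd}I$ lowers it by at most $\frac12$.
On the resulting set of matrices, it has Lipschitz constant $\operatorname{poly}(d,N)$, so the ellipsoid method reaches the required accuracy in polynomial time.
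Every other step is a sum of at most $N+n6^n=\operatorname{poly}(d,N)$ explicit matrices of size at most $d\times d$, or an eigendecomposition of such a matrix.
\end{proof}

\end{document}
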